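# Ginzburg–Landau minimizers in three dimensions are straight vortex lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonconstant entire minimizer $u:\mathbb R^3\to\mathbb C$ of the Ginzburg–Landau energy is a straight vortex line of degree one. No assumption is made on energy growth or on the behaviour at infinity. This proves a conjecture of Sandier and Shafrir. It follows that, for arbitrary boundary data, the interior vortex filaments of minimizers are smooth curves with a universal core. One step of the proof also gives the endpoint $L^{2,\infty}$ gradient bound for Landau–de Gennes minimizers with line defects.

## 1. Introduction

Put
$$W(z)=\tfrac14(1-|z|^2)^2,\qquad e_\varepsilon(u)=\tfrac12|\nabla u|^2+\varepsilon^{-2}W(u),\qquad E_\varepsilon(u;A)=\int_Ae_\varepsilon(u).$$
We drop the subscript when $\varepsilon=1$. A *local minimizer* minimizes the energy in each ball among maps with the same trace. An *entire minimizer* is a local minimizer of $E$ on the whole space.

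As $\varepsilon\to0$, the energy of three-dimensional minimizers concentrates on straight segments. This is due to Lin and Rivière [LR] for Ginzburg–Landau and to Canevari [C] for the Landau–de Gennes model. Uniform $W^{1,p}$ bounds for $p<2$ and uniform potential bounds were proved in [BBM, BOS] for the first model. Fu, Wang and Wang [FWW1] proved them for the second. General vacuum manifolds are treated in [CFW1, CFW2].

These results do not describe a line defect at its own scale $\varepsilon$. That requires a classification of entire minimizers.

In the plane, Mironescu [M] and Sandier [S2] showed that the only nonconstant entire minimizer, up to symmetries, is the radial vortex $U=f(r)e^{i\theta}$. Sandier and Shafrir [SS] conjectured that the same holds in $\mathbb R^3$. They proved that an entire minimizer with $\liminf_{R\to\infty} E(u;B_R)/(R\log R)<2\pi$ is constant. The straight vortex attains the value $2\pi$. To my knowledge, the conjecture was open even for minimizers attaining this value.

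**Theorem A.** *Every entire minimizer $u:\mathbb R^3\to\mathbb C$ is either a constant of modulus one or, after a rigid motion of $\mathbb R^3$, equal to $U(x_1,x_2)$.*

This is a codimension-two counterpart of Savin's theorem [Sa]. Minimality is needed, since there are helical solutions [DDMR]. Related classifications assume an energy bound: see [MP] for maps $\mathbb R^3\to\mathbb R^3$, and [DHP] for the self-dual abelian Higgs model at multiplicity one.

**Corollary B.** *For each $\delta>0$ there is $L$ with the following property. Let $u_\varepsilon$ be a local minimizer of $E_\varepsilon$ in an open set $\Omega\subset\mathbb R^3$. If $|u_\varepsilon(x)|\le\frac12$ and $\operatorname{dist}(x,\partial\Omega)>L\varepsilon$, then $u_\varepsilon(x+\varepsilon\,\cdot)$ is $\delta$-close in $C^2(B_{1/\delta})$ to a straight vortex. In particular, for an absolute constant $L_0$, the zero set of $u_\varepsilon$ in $\{\operatorname{dist}(\cdot,\partial\Omega)>L_0\varepsilon\}$ is a smooth embedded one-manifold.*

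*Proof.* The Keller–Osserman bound and elliptic estimates make any sequence of rescaled counterexamples compact in $C^2_{\rm loc}$. The limit is an entire minimizer, so Theorem A applies. Finally, $\nabla U(0)$ has rank two. ∎

For the Landau–de Gennes model we do not classify the cores, but we reach the endpoint of the estimate in [FWW1]. Here $W$ is replaced by
$$f_b(Q)=k_0-\tfrac a2\operatorname{tr}Q^2-\tfrac b3\operatorname{tr}Q^3+\tfrac c4(\operatorname{tr}Q^2)^2$$
on symmetric traceless $3\times3$ matrices, with $a,b,c>0$ and $\min f_b=0$.

**Theorem C.** *Let $Q_\varepsilon$, $0<\varepsilon<1$, be Landau–de Gennes local minimizers in a bounded domain $\Omega\subset\mathbb R^3$, with $|Q_\varepsilon|\le M$ and energy at most $M(1+\log\frac1\varepsilon)$. Then $\sup_\varepsilon\|\nabla Q_\varepsilon\|_{L^{2,\infty}(K)}<\infty$ for every $K\Subset\Omega$.*

### Outline

Section 2 proves an epiperimetric inequality that quantifies the repulsion in a bundle of many vortex lines. It yields $E(u;B_R)\sim2\pi nR\log R$ with $n$ an integer (Section 3). Blow-downs are then lines of degree $k\ge n$ (Sections 4–5).

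Balance of forces gives $n=k^2$, hence $n=k=1$. Balance of torques shows that the vortex set is flat at a polynomial rate (Section 6). A cut-and-paste argument finishes the proof (Section 7). Theorem C is proved in Section 8.

### Standard facts

We identify $\mathbb C$ with $\mathbb R^2$ and write $j(v)=(iv)\cdot dv$. Let $u$ be an entire minimizer in $\mathbb R^3$.

**(F1)** The map $u$ solves $-\Delta u=u(1-|u|^2)$, satisfies $|u|\le1$ [F], and has bounded derivatives of all orders. The field $j(u)$ and the symmetric tensor $T=e(u)I-(\partial_iu\cdot\partial_lu)_{il}$ are divergence free.

**(F2)** The function $\Theta_x(t)=e^{-t}E(u;B_{e^t}(x))$ satisfies, with $r=e^t$,
$$\dot\Theta_x(t)=\int_{\partial B_r(x)}|\partial_ru|^2+\frac2r\int_{B_r(x)}W(u).$$

**(F3)** ($\eta$-ellipticity [BBO].) For each $\sigma>0$ there are $\eta>0$ and $R_0$ such that $|u(x)|\le1-\sigma$ implies $E(u;B_r(x))\ge\eta r\log r$ for all $r\ge R_0$.

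**(F4)** ([M, S2].) The vortex $U$ is an entire minimizer in $\mathbb R^2$. Every planar solution with $\int W<\infty$ and degree one at infinity equals $e^{i\alpha}U(\cdot-x_0)$. Also $1-|U|\le C(1+r)^{-2}$ and $|\nabla^mU|\le C(1+r)^{-m}$ for $m=1,2$.

## 2. An epiperimetric inequality

In this section $t$ exceeds a large absolute constant, $\varepsilon=e^{-t}$, and maps take values in the closed unit disc. Unmarked norms and integrals are over $S^2$. For $g\in H^1(S^2)$ put
$$F(g)=\int_{S^2}e_\varepsilon(g),\qquad m(g)=\min_{v|_{S^2}=g}E_\varepsilon(v;B_1),\qquad D(g)=F(g)-m(g).$$
The homogeneous extension shows that $D(g)\ge0$. For $p\in S^2$ let $\delta_p(x)=|x\times p|$.

**Proposition 2.1.** *Let $g$ be smooth.*

*(a) If $F(g)\le\varepsilon^{-5/2}$, then $m(g)\le Ct\,(1+D(g))^{3/5}$.*

*(b) If $F(g)\le Mt$ and $t\ge t_0(M)$, there are an integer $n\geq 0$ and $p\in S^2$ such that*
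$$|F(g)-2\pi nt|\le C_M(D(g)+\log t),\qquad \int\delta_p^2\,e_\varepsilon(g)\le C_M\sqrt{t(1+D(g))}.$$

What matters in (a) is that the exponent is less than one and the factor is exactly $t$.

### 2.1. Extension and gluing

Let $[g]$ denote the $H^{1/2}$ seminorm.

**Lemma 2.2.** *(i) We have $m(g)\le C(1+t[g]^2+\varepsilon tF(g))$ and $[g]^2\le C\|\nabla g\|_{6/5}$.*

*(ii) For $\varepsilon\le s\le1/6$,*
$$m(g_0)\le m(g_1)+Ct\big(s(1+F(g_0)+F(g_1))+s^{-1}\|g_0-g_1\|_2^2\big).$$

*Proof.* We use the averaging device of Hardt and Lin [HL]. For $|a|<\frac12$, let $\Pi_a(z)$ be $\min(1,|z-a|/\varepsilon)$ times the point where the ray from $a$ through $z$ meets the unit circle. Then
$$|D\Pi_a(z)|\le C/\max(|z-a|,\varepsilon),\qquad|\Pi_a(z)-z|\le C(1-|z|),$$
and $W(\Pi_a(z))=0$ unless $|z-a|<\varepsilon$. So for any $v$, the average over $a$ of $e_\varepsilon(\Pi_av)$ is at most $C(1+t|\nabla v|^2)$. Moreover, linear interpolation between $g$ and $\Pi_ag$ across a shell of thickness $s\ge\varepsilon$ costs at most $Cs(F(g)+F(\Pi_ag))$.

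For (i), use such a shell with $s=\varepsilon$, fill it with $\Pi_a$ of the harmonic extension, and average over $a$.

For (ii), use three shells joining $g_0,\Pi_ag_0,\Pi_ag_1,g_1$. The middle one carries $\Pi_a$ of the linear interpolation between $g_0$ and $g_1$. Fill the inner ball with a shrunken minimizer for $g_1$, noting that shrinking lowers the energy, and average over $a$.

Finally, the mean of $|g(x)-g(y)|^2$ over pairs at distance $s$ is at most $C\min\{1,(s\|\nabla g\|_{6/5})^{6/5}\}$. Integrating against $s^{-2}ds$ bounds $[g]^2$. ∎

### 2.2. Regularization and the Hopf differential

Fix a smooth $g$. Put $\Lambda=1+D(g)$ and $\tau(h)=\Delta h+\varepsilon^{-2}h(1-|h|^2)$. We use a gradient flow as a competitor, as in [CSV].

**Lemma 2.3.** *There is a smooth $h$ with $F(h)\le F(g)\le F(h)+C\Lambda$ and*
$$D(h)+\int\Big(|\tau(h)|^2+\varepsilon^{-2}W(h)+(1-|h|^2)|\nabla h|^2+\big|\nabla|h|^2\big|^2\Big)\le C\Lambda.\tag{2.1}$$
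*Moreover, for every $p$,*
$$\int\delta_p^2e_\varepsilon(g)\le\int\delta_p^2e_\varepsilon(h)+C\big(\Lambda+\sqrt{\Lambda F(g)}\big).$$

*Proof.* Solve $\partial_sg_s=\tau(g_s)$ with $g_0=g$. Then $|g_s|\le1$ and $\frac d{ds}F(g_s)=-\|\tau(g_s)\|_2^2$.

Define $v(e^{-s}x)=g_s(x)$ for $0\le s\le\sigma$, and use a shrunken minimizer for $g_\sigma$ in the remaining ball. Computing the energy of $v$ and integrating by parts in $s$ gives
$$D(g)\ge e^{-\sigma}D(g_\sigma)+\int_0^\sigma e^{-s}\int\Big(\tfrac12|\tau(g_s)|^2+(1-e^{-2s})\varepsilon^{-2}W(g_s)\Big)ds .$$
Hence for some $\sigma\in[1,2]$ the map $h=g_\sigma$ satisfies the energy comparison and the bounds on the first three terms in (2.1). The weighted estimate follows by integrating
$$\frac d{ds}\int\phi\, e_\varepsilon(g_s)=-\int\phi|\tau|^2-\int\tau\cdot(\nabla\phi\cdot\nabla g_s),\qquad\phi=\delta_p^2 .$$

Now $\|1-|h|^2\|_2\le C\varepsilon\sqrt\Lambda$, so $\|\Delta h\|_2\le C\varepsilon^{-1}\sqrt\Lambda$. The Gagliardo–Nirenberg inequality $\|\nabla h\|_4^2\le C\|h\|_\infty\|\Delta h\|_2$ bounds the fourth term. The fifth is bounded using
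$$\tfrac12\int\big|\nabla|h|^2\big|^2=\int(1-|h|^2)\big(|\nabla h|^2+h\cdot\Delta h\big).\qquad∎$$

Fix this $h$, and put $V_p=\int\delta_p^2|\nabla h|^2$.

**Lemma 2.4.** *For every $p\in S^2$, $\ \|\nabla h\|_{6/5}^2\le C(\Lambda+\sqrt{\Lambda V_p})$.*

*Proof.* Take a stereographic coordinate $z$ in which $\pm p$ are $0$ and $\infty$. Let $\Phi=(h_z\cdot h_z)\,dz^2$ be the Hopf differential, with the dot product extended complex bilinearly.

The field $Y=z\partial_z$ is smooth on $S^2$, with $|Y|\simeq\delta_p$. Hence $\alpha=z(h_z\cdot h_z)\,dz$ is a smooth $(1,0)$-form with $|\alpha|\simeq\delta_p|\Phi|$. The sphere carries no holomorphic one-form, so $\alpha=\partial\zeta$ for a function $\zeta$. With $w=\varepsilon^{-2}W(h)$, differentiation gives
$$\tfrac12\Delta\zeta=\Delta h\cdot Yh=\tau(h)\cdot Yh-w\operatorname{div}Y+\operatorname{div}(wY).$$
The Green function bound and the weak $(1,1)$ Calderón–Zygmund estimate give
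$$\|\delta_p\Phi\|_{9/10}\le C\|\nabla\zeta\|_{L^{1,\infty}}\le C(\Lambda+\sqrt{\Lambda V_p}).$$
Since $\delta_p^{-9/5}$ is integrable, Hölder's inequality gives the same bound for $\|\Phi\|_{3/5}$.

Let $\sigma_1\ge\sigma_2$ be the singular values of $\nabla h$. Then $\sigma_1^2-\sigma_2^2\simeq|\Phi|$ and $|h|\sigma_2\le|h\cdot\nabla h|$. Therefore
$$|\nabla h|^2\le C\big(|\Phi|+|\nabla|h|^2|^2+(1-|h|^2)|\nabla h|^2\big),$$
and (2.1) finishes the proof. ∎

### 2.3. Products of straight vortices

Let $L_1,\dots,L_N$ be oriented lines, with $L_\alpha$ meeting $S^2$ at points $p_\alpha,q_\alpha$ such that $|p_\alpha-q_\alpha|\ge\frac15$. Let $d_\alpha$ be the distance to $L_\alpha$, let $\theta_\alpha$ be the angle around it, and set
$$v_\alpha=\min(1,d_\alpha/\varepsilon)e^{i\theta_\alpha}.$$
A triangle inscribed in $S^2$ has circumradius at most one, so
$$d_\alpha(x)\ge\tfrac12|x-p_\alpha||x-q_\alpha|\qquad(x\in S^2).\tag{2.2}$$
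Thus the trace of $v_\alpha$ is unimodular outside $C\varepsilon$-discs about $p_\alpha$ and $q_\alpha$. It satisfies $\|\nabla v_\alpha\|_{3/2}\le C$ and $F(v_\alpha)\le Ct$. We label the endpoints so that it has degree $+1$ at $p_\alpha$ and $-1$ at $q_\alpha$.

**Lemma 2.5.** *If $\psi$ is real and harmonic in $B_1$, then $v=e^{i\psi}\prod v_\alpha$ satisfies*
$$E_\varepsilon(v;B_1)\le\pi t\sum_\alpha|p_\alpha-q_\alpha|+\pi\sum_{\alpha\ne\beta}\ \sum_{\substack{x\in\{p_\alpha,q_\alpha\}\\y\in\{p_\beta,q_\beta\}}}\log\frac1{|x-y|}+C\big(N^2+\|\nabla(\psi|_{S^2})\|_{3/2}^2\big).$$

*Proof.* The modulus and the potential contribute at most $CN^2$. Each diagonal phase term is at most
$$\tfrac12\int_{B_1}\max(d_\alpha,\varepsilon)^{-2}\le\pi t|p_\alpha-q_\alpha|+C.$$
The embedding $W^{1,3/2}(S^2)\subset W^{5/9,9/4}(S^2)$ controls $\nabla\psi$ in $L^{9/4}(B_1)$. Since $1/d_\alpha$ is bounded in $L^{9/5}(B_1)$, this handles all terms containing $\psi$.

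For the cross terms we claim that
$$\int_{B_1}\frac{1}{d_\alpha d_\beta}\le4\pi\log\frac1{d_\alpha(y)}+C\qquad(y\in L_\beta\cap\overline B_1).\tag{2.3}$$
Averaging (2.3) over $y=p_\beta,q_\beta$ and using (2.2) then proves the lemma.

Let $\vartheta$ be the angle between the two lines. If $\vartheta\ge\pi/4$, there are uniformly nondegenerate affine coordinates in which $d_\alpha\ge|x_1|^{1/4}|x_2|^{3/4}$ and $d_\beta\ge|x_1-c|^{1/4}|x_3|^{3/4}$. The integral is then bounded.

If $\vartheta<\pi/4$, take $L_\alpha$ as vertical axis and write $L_\beta=\{(c(z),z)\}$ with $c$ affine. Then $d_\beta\ge|x'-c(z)|\cos\vartheta$. Put $c_*=\max_{[-1,1]}|c|\le4$. Integrating over horizontal slices bounds the integral by
$$\frac1{\cos\vartheta}\int_{-1}^1\Big(2\pi\log\frac1{|c(z)|}+C\Big)dz\le\frac{4\pi}{\cos\vartheta}\log\frac1{c_*}+C .$$
Since $c_*\ge\tan\vartheta$, the factor $1/\cos\vartheta$ can be dropped at a bounded cost. Since $c_*\ge d_\alpha(y)$, (2.3) follows. ∎

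### 2.4. The vortices form two antipodal clusters

Put $\kappa=F(h)/t$ and $H=\Lambda+\kappa^2$.

**Lemma 2.6.** *If $\kappa\le t^{3/4}$ and $\Lambda\le t^2$, there are an integer $n\geq0$ and $p\in S^2$ with*
$$V_p\le CH,\qquad |F(h)-2\pi nt|\le C(\Lambda+\kappa^2\log t).$$

*Proof.* **Step 1: vortex discs.** Set
$$\tilde h=h/\max(|h|,\tfrac12),\qquad\mu=\big(\tfrac12+2(1-|h|^2)\big)|\nabla h|^2.$$
Then $\int\mu=F(h)+O(\Lambda)$, and $\mu\ge\frac12|\nabla\tilde h|^2$ where $|h|\ge\frac12$.

By (2.1) and the coarea formula, some regular level set $\{|h|=\lambda\}$ with $\lambda\in(\frac12,\frac34)$ has length at most $C\varepsilon\Lambda$. The set $\{|h|\le\lambda\}$ has area at most $C\varepsilon^2\Lambda$. It is therefore covered by disjoint discs of total radius at most $\rho_0:=C\varepsilon\Lambda$.

Grow and merge these discs as in [J, S1], up to total radius $\rho=t^{-100}$. The construction applies unchanged on $S^2$, where circles of radius $r$ have length at most $2\pi r$. We obtain disjoint discs $B$, with degrees $d_B$, such that
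$$S_B:=\int_B\mu-\pi|d_B|\log(\rho/\rho_0)\ge0.$$
The degrees sum to zero. List the centres of the discs of positive degree, with multiplicity, as $a_1,\dots,a_n$, and those of negative degree as $b_1,\dots,b_n$. Since $\int\mu\le5F(h)$, we have $n\le C\kappa$. If $n=0$, the sums below are empty and $p$ is arbitrary.

Order the $b_i$ so as to maximize $G=\sum_i(2-|a_i-b_i|)$. Averaging over all orderings gives
$$\sum_{i,l}(2-|a_i-b_l|)\le nG.\tag{2.4}$$
Let $\Gamma(x,y)=-\frac12\log(|x-y|^2+\rho^2)$, so that $-C\le\Gamma\le C\log t$. By (2.4), at most $nG$ pairs satisfy $|a_i-b_l|\le1$. Hence
$$\sum_{i,l}|\Gamma(a_i,b_l)|\le C(n^2+nG\log t).\tag{2.5}$$
Put $J=\pi\sum_{i\ne l}(\Gamma(a_i,a_l)+\Gamma(b_i,b_l))$. We will find this same interaction term in a lower bound for $F(h)$ and in an upper bound for $m(h)$.

**Step 2: lower bound.** A computation gives $-\Delta\Gamma(\cdot,x)=2\pi\nu_x-\frac12$, where $\nu_x$ is a probability density bounded by $C\rho^2(|\cdot-x|^2+\rho^2)^{-2}$. Also $|\Gamma(w,y)-\Gamma(x,y)|\le\log(1+|w-x|/\rho)$. It follows that
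$$\int\nabla\Gamma(\cdot,x)\cdot\nabla\Gamma(\cdot,y)=2\pi\Gamma(x,y)+O(1).$$
Let $\Psi=\sum_i(\Gamma(\cdot,a_i)-\Gamma(\cdot,b_i))$ and $I=\frac12\int|\nabla\Psi|^2$. Then
$$I=2\pi n\log\tfrac1\rho+J+O(n^2+nG\log t),\qquad2\pi\sum_i(\Psi(a_i)-\Psi(b_i))=2I+O(n^2).$$

Since $|\nabla\Psi|\le Cn/\rho$, the intervals $\Psi(B)$ have total length at most $Cn$. Compose $\Psi$ with the $1$-Lipschitz function that collapses these intervals. The result $\tilde\Psi$ is constant on each disc, and satisfies $|\tilde\Psi-\Psi|\le Cn$ and $|\nabla\tilde\Psi|\le|\nabla\Psi|$.

Let $\mathcal O$ be the complement of the discs. The form $j(\tilde h)$ is closed there. For $\xi=\pm{*}d\tilde\Psi$ with the appropriate sign, Stokes' theorem gives
$$\int_{\mathcal O}j(\tilde h)\cdot\xi=2\pi\sum_B d_B\tilde\Psi|_B=2I+O(n^2).$$
On $\mathcal O$, the function $\varsigma=\mu-j(\tilde h)\cdot\xi+\frac12|\xi|^2$ satisfies
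$$\varsigma\ge0,\qquad\mu\le2\varsigma+|\nabla\Psi|^2.\tag{2.6}$$
With $S=\sum_BS_B+\int_{\mathcal O}\varsigma$, we obtain
$$\int\mu=2\pi n\log(\rho/\rho_0)+S+2I-\tfrac12\int_{\mathcal O}|\xi|^2+O(n^2).\tag{2.7}$$
Now $\frac12\int_{\mathcal O}|\xi|^2\le I$ and $n\log(C\Lambda)\le CH$. Therefore
$$F(h)\ge2\pi nt+J+S-C(H+nG\log t).\tag{2.8}$$

**Step 3: upper bound.** If $|a_i-b_i|\ge\frac14$, join $a_i$ to $b_i$ by a chord. Otherwise choose $c_i\in S^2$ with $|c_i-a_i|=\frac12$, and use the two chords $[a_i,c_i]$ and $[c_i,b_i]$. There are at most $2G$ chords of the second kind. All chords have length at least $\frac14$, and their total length is at most $2n-G/3$.

Move all endpoints independently and uniformly at random within discs of radius $\rho$. For two endpoints originally at $x$ and $y$, the mean of $\log(1/\text{distance})$ is at most $\Gamma(x,y)+C$. By (2.5), there is an outcome for which the interaction term in Lemma 2.5 is at most $J+C(n^2+nG\log t)$. Fix this outcome and the corresponding $v_\alpha$.

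On $S^2$ take the Hodge decomposition
$$j(\tilde h)-\sum_\alpha j(v_\alpha)=d\psi+{*}d\chi .$$
We have $\|\nabla\psi\|_2\le t^2$. Moreover $\operatorname{div}j(h)=(ih)\cdot\tau(h)$ and $|j(\tilde h)-j(h)|\le C(1-|h|^2)|\nabla h|$. So (2.1) and the $L^{3/2}$ boundedness of the Hodge projection give
$$\|\nabla\psi\|_{3/2}\le C(\sqrt\Lambda+n).$$

The two-forms $dj(\tilde h)$ and $\sum dj(v_\alpha)$ have mass at most $Ct^2$. Each differs from $2\pi\sum(\delta_{a_i}-\delta_{b_i})$, where $\delta$ now denotes a Dirac mass, by moving mass a distance at most $C\rho$. Testing against $W^{1,3}\subset C^{1/3}$ gives
$$\|\nabla\chi\|_{3/2}\le Ct^2\rho^{1/3}\le t^{-30}.$$

Extend $\psi$ harmonically, let $v=e^{i\psi}\prod v_\alpha$, and let $g_1$ be its trace. Then $F(g_1)\le Ct^4$. Outside a set of area $C\varepsilon^2t^2$, the map $\tilde h\bar g_1$ is unimodular and $j(\tilde h\bar g_1)={*}d\chi$. Thus $\|\nabla(\tilde h\bar g_1)\|_1\le Ct^{-30}$.

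After adding a constant to $\psi$, the Sobolev–Poincaré inequality gives $\|h-g_1\|_2\le Ct^{-30}$. Lemma 2.2(ii) with $s=t^{-10}$ gives $m(h)\le m(g_1)+1$. Lemma 2.5 now yields
$$m(h)\le2\pi nt-\tfrac\pi3tG+J+C(H+nG\log t).\tag{2.9}$$

**Step 4: conclusion.** Subtract (2.9) from (2.8). Since $D(h)\le C\Lambda$ and $n\log t\le Ct^{3/4}\log t=o(t)$, we get
$$tG+S\le CH.\tag{2.10}$$
The estimate for $F(h)$ follows from (2.7), because $I\le Cn^2\log t$.

For unit vectors, $|a+b|^2\le4(2-|a-b|)$. So (2.4) gives $\sum_{i,l}|a_i+b_l|^2\le4nG$. Choose $p$ among the $a_i$ with $\sum_l|p+b_l|^2\le4G$. The triangle inequality then gives $\sum_i|a_i-p|^2\le16G$. Thus
$$\sum_i\big(\delta_p(a_i)^2+\delta_p(b_i)^2\big)\le20G.$$
The discs therefore contribute at most $C(S+tG+1)$ to $V_p$. Also $\|\delta_p\nabla\Gamma(\cdot,x)\|_2\le C(1+\delta_p(x)\sqrt{\log t})$. By (2.6), the set $\mathcal O$ contributes at most $C(S+n^2+nG\log t)$. Now apply (2.10). ∎

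### 2.5. Proof of Proposition 2.1

Part (b) follows from Lemmas 2.3 and 2.6, since $\kappa\le M$ and $\Lambda\le1+Mt$.

For (a), Lemmas 2.2(i) and 2.3 give a constant $C_1\ge1$ with
$$F(g)\le F(h)+C_1\Lambda,\qquad F(g)\le C_1(\Lambda+t\|\nabla h\|_{6/5}).$$
Suppose first that $F(g)\le2C_1\Lambda$. Since $\varepsilon F(g)\le F(g)^{3/5}$, Lemma 2.2(i) gives $m(g)\le Ct(1+F(g))^{3/5}\le Ct\Lambda^{3/5}$.

Otherwise $m(g)\le F(g)\le2\kappa t$, $\Lambda\le\kappa t$, and $\kappa\le C\|\nabla h\|_{6/5}$. By Lemma 2.4,
$$\kappa^2\le C(\Lambda+\sqrt{\Lambda V_p})\quad\text{for every }p.$$
If $\kappa\le t^{3/4}$, Lemma 2.6 gives $\kappa^2\le C\Lambda$. If $\kappa\ge t^{3/4}$, then $V_p\le2\kappa t\le2\kappa^{7/3}$, which gives $\kappa^{5/3}\le C\Lambda$. In both cases $\kappa\le C\Lambda^{3/5}$. ∎

## 3. Energy growth and quantization

In Sections 3–7, $u$ is an entire minimizer. Put
$$Z=\{|u|\le1-\sigma_0\},\qquad N_x(t)=\frac{\Theta_x(t)}{2\pi t},$$
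where $\sigma_0\in(0,\frac12)$ is an absolute constant fixed in Lemma 4.1.

**Proposition 3.1.** *(i) For all $x$ and $r\ge2$, we have $E(u;B_r(x))\le Cr\log r$ and $|Z\cap B_r(x)|\le Cr$.*

*(ii) As $t\to\infty$, $N_x(t)$ tends to an integer $n$ independent of $x$. If $Z\neq\emptyset$, then $n\ge1$. If $n=1$, the convergence is uniform for $x\in Z$.*

*Proof.* Let $g=u(x+e^t\,\cdot)|_{S^2}$. By minimality $m(g)=\Theta_x(t)$. Also $F(g)\le\Theta_x+\dot\Theta_x$, so $D(g)\le\dot\Theta_x$. By (F1), $F(g)\le C\varepsilon^{-2}$. Proposition 2.1(a) gives
$$t\dot N_x\ge cN_x^{5/3}-N_x-1\qquad(t\ge t_0).$$
If $N_x$ ever exceeded a large absolute constant, it would blow up at a finite time, because $\int^\infty dt/t=\infty$. This proves the energy bound.

Next, $\operatorname{dist}(\Theta_x,2\pi t\mathbb Z)\le C(\dot\Theta_x+\log t)$. This follows from Proposition 2.1(b) when $\dot\Theta_x\le t$, and is trivial otherwise. Hence
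$$\dot N_x\ge c\operatorname{dist}(N_x,\mathbb Z)-C\frac{\log t}t .$$
Fix a small $\eta>0$. After a time independent of $x$, the function $N_x$ increases at speed at least $c\eta/2$ on each interval $[l+\eta,l+1-\eta]$, $l\in\mathbb Z$.

It follows that $N_x$ converges to an integer $n$, and that $N_x\le n+o(1)$ uniformly in $x$. Inclusions of balls show that $n$ does not depend on $x$. For $x\in Z$, (F3) bounds $N_x$ away from zero, so $N_x\ge1-o(1)$ uniformly on $Z$. This proves (ii).

The volume bound is a variant of an argument in [BOS, FWW1]. Let $r$ be large and $y\in Z\cap B_r(x)$. Integrating (F2) over $t\in[\frac12\log r,\log r]$ gives $s_y\in[\sqrt r,r]$ with $\int_{B_{s_y}(y)}W(u)\le Cs_y$. By (F3), $s_y\log r\le CE(u;B_{s_y/5}(y))$. Vitali's covering lemma gives
$$|Z\cap B_r(x)|\le CE(u;B_{2r}(x))/\log r\le Cr.\qquad∎$$

## 4. The Biot–Savart law

Off $Z$, write locally $u=|u|e^{i\varphi}$. Let $\hat u$ be a smooth function of $u$ that equals $u/|u|$ off $Z$, and put $\omega=\operatorname{curl}j(\hat u)$. This field is bounded, divergence free and supported in $Z$. Hence
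$$\int_{B_r(x)}|\omega|\le Cr\quad\text{for all }x,r.\tag{4.1}$$
Let $\mathcal K=\nabla\frac1{4\pi|x|}$.

**Lemma 4.1.** *If $Z=\emptyset$, then $u$ is a constant of modulus one. Otherwise, at points $y$ where $d=\operatorname{dist}(y,Z)$ is large,*
$$|\nabla\varphi|\le\frac Cd,\qquad1-|u|+|\nabla|u||\le\frac C{d^2},\qquad\Big|\nabla\varphi(y)-\int\mathcal K(y-w)\times\omega(w)\,dw\Big|\le\frac{C\log d}{d^2}.$$

*Proof.* In $B_d(y)$ we have $\operatorname{div}(|u|^2\nabla\varphi)=0$. Fix $\sigma_0$ so small that the interior $W^{1,60}$ estimate holds for this perturbation of the Laplacian. Combine that estimate with the energy bound and with Schauder estimates on unit balls:
$$|\nabla\varphi(y)|+|\nabla^2\varphi(y)|\le Cd^{1/20}\sqrt{\log d}/d\le Cd^{-9/10}.$$
The function $q=1-|u|$ solves $-\Delta q+|u|(1+|u|)q=|u||\nabla\varphi|^2$. By the maximum principle and interior estimates,
$$q(y)+|\nabla q(y)|\le C\Big(\sup_{B_{d/2}(y)}|\nabla\varphi|^2+e^{-cd}\Big).\tag{4.2}$$
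If $Z=\emptyset$, these estimates hold for arbitrarily large $d$, which proves the first assertion.

Let $\mathcal R=j(u)-j(\hat u)$. Then $|\mathcal R|\le C(1-|u|^2)|\nabla u|\le Ce(u)$ everywhere, and $|\mathcal R|+|\nabla\mathcal R|\le Cd^{-27/10}$ on $B_{d/2}(y)$.

Apply the Helmholtz representation to $\chi_Lj(u)$, where $\chi_L$ is a cutoff at radius $L$. Since $\operatorname{div}j(u)=0$ and $L^{-3}\int_{B_{2L}}|j(u)|\to0$,
$$j(u)(y)=\lim_{L\to\infty}\int\chi_L\,\mathcal K(y-\cdot)\times(\omega+\operatorname{curl}\mathcal R).$$
Integrate the $\mathcal R$ term by parts outside $B_1(y)$. It is bounded by
$$Cd^{-27/10}+C\int_{|w-y|>1}|\mathcal R||w-y|^{-3}\,dw\le Cd^{-2}\log d,$$
where the energy bound is used on dyadic shells outside $B_{d/2}(y)$. This proves the third estimate. The first then follows from (4.1), and the second from (4.2). ∎

**Lemma 4.2.** *Let $\ell$ be a line through $x$ with unit direction $\mathbf e$. Suppose that $Z\cap B_{10s}(x)$ lies within distance $b\le s/100$ of $\ell$, and let $k$ be the degree of $u$ around this tube. Then $|k|\le C$, and for every smooth field $\xi$ supported in $B_{5s}(x)$,*
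$$\Big|\int\omega\cdot\xi-2\pi k\int_\ell\xi\cdot\mathbf e\Big|\le Csb\|\nabla\xi\|_\infty .$$

*Proof.* Take $x=0$ and $\mathbf e=\mathbf e_3$, and work in the cylinder $\{|y'|<5s,\ |y_3|<6s\}$. The integral of $\omega_3$ over each cross-section is $2\pi k$. So (4.1) bounds $k$.

The function $\zeta(y)=\int_0^1\xi(\lambda y',y_3)\cdot(y',0)\,d\lambda$ satisfies
$$\xi-\nabla\zeta=\xi_3(0,y_3)\mathbf e_3+O(|y'|\|\nabla\xi\|_\infty).$$
It vanishes near the ends of the cylinder, and $\omega$ vanishes near the side. Thus $\int\omega\cdot\nabla\zeta=0$ over the cylinder, and (4.1) gives the result. ∎

## 5. Blow-downs

Assume from now on that $Z\ne\emptyset$. Let $X\subset Z$ be a nonempty set on which $N_x\to n$ uniformly. We will first take a single point for $X$, and then $X=Z$ once we know that $n=1$. We write $\theta_\ell$ for the angle around an oriented line $\ell$.

**Lemma 5.1.** *Let $x_i\in X$ and $r_i=e^{t_i}\to\infty$. Let $u_i=u(x_i+r_i\,\cdot)$ and $\varepsilon_i=1/r_i$, and let $T_i$, $Z_i$ be the rescaled stress tensor and vortex set. Along a subsequence there is a line $\ell=\mathbb R\mathbf e$ such that:*

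1. *$e_{\varepsilon_i}(u_i)/t_i\rightharpoonup\pi n\,\mathcal H^1|_\ell$ and $T_i/t_i\rightharpoonup\pi n\,\mathbf e\otimes\mathbf e\,\mathcal H^1|_\ell$;*
2. *the sets $Z_i$ accumulate only on $\ell$;*
3. *the degree of $u_i$ around $\ell$ is a constant $k$ with $|k|\ge n$.*

*Proof.* (1) Let $\mu$ and $\mathcal T$ be subsequential limits. Then $\mu(B_\lambda)=2\pi n\lambda$ for all $\lambda>0$.

Fix $\lambda$. The function $\Theta_{x_i}$ increases by $o(t_i)$ on each interval $[t_i-L,t_i+L]$. So there is $R\in[\lambda r_i,2\lambda r_i]$ with $\dot\Theta_{x_i}(\log R)=o(t_i)$. Take $x_i$ as origin. By (F2),
$$\frac1R\int_{B_R}W(u)=o(t_i),\qquad\frac1R\int_{B_R}|\partial_ru|^2\le\int_{-\infty}^{\log R}\frac{e^s}R\,\dot\Theta_{x_i}(s)\,ds=o(t_i).$$
Proposition 2.1(b), applied to $g=u(R\,\cdot)|_{S^2}$, gives $p=p_i$ with $\int\delta_p^2e_{1/R}(g)=o(t_i)$.

Test $\operatorname{div}T=0$ with the field $\phi(y)y$, where $\phi(y)=\delta_p^2(y/|y|)$. Since $\operatorname{tr}T=e(u)+2W(u)$, we get
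$$\frac1R\int_{B_R}\phi\,e(u)\le\int_{S^2}\delta_p^2e_{1/R}(g)+\frac CR\int_{B_R}|\partial_ru||\nabla u|=o(t_i).$$
So $\mu|_{B_\lambda}$ is carried by a line $\ell$ through $0$. Since $n\ge1$, the line does not depend on $\lambda$.

Take $\ell$ to be the third axis. The measure $\mathcal T$ is symmetric, divergence free and carried by $\ell$. Testing with $y_1\xi$ and $y_2\xi$ shows that only $\mathcal T_{33}$ is nonzero. It is then a constant multiple of $\mathcal H^1|_\ell$. As $\operatorname{tr}\mathcal T=\mu$, (1) follows.

(2) This follows from (1) and (F3).

(3) By Lemma 4.2 we may assume that the degree is a constant $k$, and the rescaled fields $\omega$ converge to $2\pi k\,\mathbf e\,\mathcal H^1|_\ell$. By Lemma 4.1 and (4.1), along a further subsequence $u_i\to\gamma e^{ik\theta_\ell}$ locally uniformly off $\ell$, where $|\gamma|=1$.

By (F3), for large $s\le r$, an $s$-separated subset of $Z\cap B_{3r}(x)$ has at most
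$$C\frac{r\log r}{s\log s}\le C(r/s)^{5/4}$$
points. Also $|\nabla u|\le C/(1+\operatorname{dist}(\cdot,Z))$. Summing over dyadic distances shows that $\nabla u_i$ is bounded in $L^{3/2}(B_2)$. After changing $r_i$ by a factor in $[1,2]$, the traces $g_i$ on $S^2$ are bounded in $W^{1,3/2}$ and satisfy $F(g_i)\le Ct_i$.

Take $|k|$ lines parallel to $\ell$, within $C/t_i$ of $\ell$ and at mutual distances at least $1/t_i$. Lemma 2.5, with constant $\psi$, gives products $v_i\to\gamma e^{ik\theta_\ell}$ of energy at most $2\pi|k|t_i+C\log t_i$.

The maps $g_i\bar v_i$ are bounded in $W^{1,3/2}(S^2)$ and tend to $1$ almost everywhere. By compact embedding, $[g_i\bar v_i]\to0$. By Lemma 2.2(i), they have extensions $w_i$ with $|w_i|\le1$ and energy $o(t_i)$.

The product $v_iw_i$ has energy at most $(2\pi|k|+o(1))t_i$. Its trace $g_i|v_i|^2$ is within $C\varepsilon_i$ of $g_i$ in $L^2$. Lemma 2.2(ii) with $s=\varepsilon_i$ and minimality give $n\le|k|$. ∎

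Define the width
$$b(r)=\sup_{x\in X}\ \min_{\ell\ni x}\ \max_{y\in Z\cap\overline B_{10r}(x)}\operatorname{dist}(y,\ell),$$
and let $\ell_{x,r}$ be an optimal line. Lemma 5.1 gives $b(r)=o(r)$.

When the degree around a tube is nonzero, every cross-section contains a zero of $u$. In Lemma 5.1 the optimal lines therefore converge to $\ell$. So for $r\ge r_0$, with $r_0$ large, the degree around $\ell_{x,r}$ is nonzero. Choose the direction $\mathbf e_{x,r}$ that makes it positive.

The same fact about cross-sections shows that, for $x,x'\in X$ with $|x-x'|\le r$ and $r_0\le r\le r'\le2r$,
$$|\mathbf e_{x,r}-\mathbf e_{x',r'}|\le C(b(r)+b(r'))/r,\tag{5.1}$$
and that the two degrees agree. Thus the degree is a single integer $k\ge n$, independent of $x\in X$ and $r\ge r_0$.

## 6. Balance of force and torque

Let $\mathcal D_{x,r}$ be the disc of radius $r$ centred at $x$ and orthogonal to $\mathbf e_{x,r}$. Define
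$$\mathsf P(x,r)=\int_{\mathcal D_{x,r}}T\mathbf e_{x,r},\qquad\mathsf M(x,r)=\int_{\mathcal D_{x,r}}(y-x)\times T\mathbf e_{x,r}.$$
Since $T$ is symmetric and divergence free, both fluxes depend only on the oriented boundary circle. Their use here is modelled on the balancing formulas of [KKS]. The relation between energy growth and the square of the degree is also central in [PS].

In Lemma 5.1, $T_i$ is locally bounded off $\ell$ by Lemma 4.1. So $\mathsf P(x_i,r_i)$ differs by $O(1)$ from the flux of $T_i$ through any cross-section of the unit cylinder around $\ell$. Averaging over these sections gives
$$\mathsf P(x,r)=\big(\pi n\,\mathbf e_{x,r}+o(1)\big)\log r\quad\text{uniformly for }x\in X.\tag{6.1}$$

Let $\beta$ be any nonincreasing function with $\beta(r)\ge\max(b(r)/r,\,r^{-4/5})$ for $r\ge1$. In the next two lemmas, the constants and $r_0$ do not depend on $\beta$.

**Lemma 6.1.** *Let $x\in X$, $r\ge r_0$ and $\ell=\ell_{x,r}$. At points $y\in B_{4r}(x)$ with $\operatorname{dist}(y,\ell)\ge r/20$,*
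$$|\nabla\varphi-k\nabla\theta_\ell|\le C\beta(r)/r,\qquad|T-T_\ell|\le C\beta(r)/r^2,$$
*where $T_\ell=k^2\big(\frac12|\nabla\theta_\ell|^2I-\nabla\theta_\ell\otimes\nabla\theta_\ell\big)$.*

*Proof.* The field $k\nabla\theta_\ell$ is the Biot–Savart integral of $2\pi k\,\mathbf e_{x,r}\mathcal H^1|_\ell$. Neither this measure nor $\omega$ charges $B_{r/25}(y)$, so we may cut off the kernel there.

Split the kernel into smooth dyadic pieces supported in $B_{5s_i}(x)$, where $s_i=2^ir$ and $i\ge0$, with gradients bounded by $Cs_i^{-3}$. By Lemma 4.2, replacing $\omega$ by the line $\ell_{x,s_i}$ in the $i$-th piece costs $C\beta(r)/s_i$. By (5.1), replacing $\ell_{x,s_i}$ by $\ell$ costs $Ci\beta(r)/s_i$. Sum over $i$ and apply Lemma 4.1. ∎

**Lemma 6.2.** *If $x,x'\in X$, $|x-x'|\le r$ and $r_0\le r\le r'\le2r$, then*
$$\mathsf P(x',r')-\mathsf P(x,r)=\pi k^2\log(r'/r)\,\mathbf e_{x,r}+O(\beta(r)),\tag{6.2}$$
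$$\mathsf M(x',r')+(x'-x)\times\mathsf P(x',r')-\mathsf M(x,r)=O(r\beta(r)).\tag{6.3}$$

*Proof.* The left sides are the force, and the torque about $x$, through any surface joining the two circles. Let $\ell=\ell_{x,r}$. We use a surface with three pieces:

- the flat annulus around $\ell$ from radius $r$ to $r'$, in the plane of $\mathcal D_{x,r}$;
- the cylinder of radius $r'$ around $\ell$, up to the height of $x'$;
- a ruled band from there to $\partial\mathcal D_{x',r'}$.

By (5.1) the band has area $O(r^2\beta(r))$, and $|T|\le Cr^{-2}$ on it.

On the other two pieces, Lemma 6.1 lets us replace $T$ by $T_\ell$. Their normal $\nu$ is orthogonal to $\nabla\theta_\ell$, so $T_\ell\nu=k^2\nu/(2\operatorname{dist}(\cdot,\ell)^2)$. By rotational symmetry both torques vanish, and so does the force through the cylinder. The force through the annulus is $\pi k^2\log(r'/r)\,\mathbf e_{x,r}$. ∎

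**Proposition 6.3.** *We have $n=k=1$. With $X=Z$, we have $b(r)\le Cr^{1/5}$ for $r\ge1$.*

*Proof.* First take $X=\{x\}$ and choose $\beta$ tending to zero. By (6.1) and (6.2),
$$|\mathsf P(x,2r)|-|\mathsf P(x,r)|\to\pi k^2\log2.$$
Summing over dyadic radii and comparing with (6.1) gives $n=k^2$. Since $k\ge n\ge1$, we get $n=k=1$.

By Proposition 3.1(ii) we may now take $X=Z$. Fix $\sigma>0$. Since $b(r)=o(r)$, there is a least $A\ge1$ such that
$$b(r)\le Ar^{1/5}+\sigma r\qquad(r\ge1).$$
Use $\beta(r)=Ar^{-4/5}+\sigma$. We have $|\mathsf M(x,r)|\le C$ for $r\in[r_0,2r_0]$. Summing (6.3) over dyadic radii with $x'=x$ gives $|\mathsf M(x,r)|\le Cr\beta(r)$ for all $r\ge r_0$. Then (6.3) with $r'=r$ gives
$$|(x'-x)\times\mathsf P(x',r)|\le Cr\beta(r)\qquad(x,x'\in Z,\ |x-x'|\le r).$$
By (6.1), for large $r$ the set $Z\cap\overline B_r(x')$ lies within $Cr\beta(r)/\log r$ of the line $x'+\mathbb R\,\mathsf P(x',r)$.

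Apply this at radius $10r$. There is $r_1$, independent of $A$ and $\sigma$, such that
$$b(r)\le\tfrac12(Ar^{1/5}+\sigma r)\qquad(r\ge r_1).$$
For $r\le r_1$ we have $b(r)\le10r_1$. Minimality of $A$ gives $A\le\max(A/2,10r_1)$, so $A\le10r_1$. Let $\sigma\to0$. ∎

## 7. Proof of Theorem A

By Lemma 4.1 we may assume that $Z\ne\emptyset$, and after a translation that $0\in Z$. Take $\beta(r)=Cr^{-4/5}$.

**Step 1: asymptotics.** By (5.1), $\mathbf e_{x,r}$ converges as $r\to\infty$ to a vector independent of $x$, at the uniform rate $r^{-4/5}$. Rotate so that this vector is $\mathbf e_3$, and write $y=(y',y_3)$. Then $|y'|\le C(1+|y_3|)^{1/5}$ on $Z$. The degree on large horizontal circles is one, so each horizontal plane contains a zero of $u$.

For $x\in Z$, let $\theta_x$ be the polar angle of $y'-x'$, and put
$$U_x(y)=U(y'-x'),\qquad s=|y-x|,\qquad\mathcal C_x=\{y:|y'-x'|\ge s/10\}.$$
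For large $s$, Lemma 6.1 with $r=s$ gives $|\nabla(\varphi-\theta_x)|\le Cs^{-9/5}$ on $\mathcal C_x$. The function $\varphi-\theta_x$ is single valued there, so it tends to a constant at infinity. Modulo $2\pi$ the constant does not depend on $x$, and a rotation about the third axis makes it zero. Together with Lemma 4.1, this gives on $\mathcal C_x$, uniformly in $x\in Z$,
$$|u-U_x|+(1+s)|\nabla(u-U_x)|\le C(1+s)^{-4/5},\qquad1-|u|^2\le C(1+s)^{-2}.\tag{7.1}$$

**Step 2: exchanging $u$ with a straight vortex.** For large $R$, choose zeros $p^\pm$ of $u$ at heights $\pm R$. The line through them has direction $\mathbf e=\mathbf e_3+O(R^{-4/5})$. Choose a rotation $\mathcal Q=I+O(R^{-4/5})$ with $\mathcal Q\mathbf e=\mathbf e_3$, and put
$$v(y)=U\big((\mathcal Q(y-p^+))'\big)=U\big((\mathcal Q(y-p^-))'\big),\qquad w=v-u.$$

Let $(\varrho,z)$ be cylindrical coordinates about this line, with $p^\pm$ at $z=\pm\bar R$. Set
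$$\chi=\chi_0\Big(\frac{\bar R-|z|}{1+\varrho}\Big),$$
where $\chi_0:\mathbb R\to[0,1]$ is smooth, vanishes on $(-\infty,1]$ and equals one on $[2,\infty)$. Thus $\chi$ is supported in a spindle whose tips are near $p^\pm$.

Consider the transition region $\mathcal A=\{1+\varrho<\bar R-|z|<2(1+\varrho)\}$, and let $s$ be the distance to the nearer of $p^\pm$. On $\mathcal A$ we have $s\le CR$ and $|\nabla\chi|\le C/(1+s)$. Apart from a bounded neighbourhood of $p^\pm$, each half of $\mathcal A$ lies in the corresponding $\mathcal C_{p^\pm}$. By (7.1) and (F4), on $\mathcal A$,
$$|w|+(1+s)|\nabla w|\le C(1+s)^{-4/5},\qquad(1-|u|^2)+(1-|v|^2)\le C(1+s)^{-2}.$$

Define
$$\tilde u=u+\chi w,\qquad\tilde v=v-\chi w,\qquad\mathcal E_R=e(\tilde u)+e(\tilde v)-e(u)-e(v).$$
The function $\mathcal E_R$ vanishes almost everywhere off $\mathcal A$. Its gradient part is $|\nabla(\chi w)|^2-\nabla w\cdot\nabla(\chi w)$. For its potential part, use
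$$1-|\tilde u|^2=(1-\chi)(1-|u|^2)+\chi(1-|v|^2)+\chi(1-\chi)|w|^2$$
and the analogous identity for $\tilde v$. We obtain
$$|\mathcal E_R|\le C(1+s)^{-16/5},\tag{7.2}$$
which is integrable in $\mathbb R^3$.

Minimality of $u$ gives $\int(e(\tilde u)-e(u))\ge0$. Minimality of $U$ on each plane orthogonal to $\mathbf e$ gives $\int(e(\tilde v)-e(v))\ge\frac12\int|\partial_{\mathbf e}\tilde v|^2$. Since $\tilde v=u$ where $\chi=1$,
$$\frac12\int_{\{\chi=1\}}|\partial_{\mathbf e}u|^2\le\int\mathcal E_R\le C.\tag{7.3}$$
Every compact set lies in $\{\chi=1\}$ for large $R$. Hence $\int_{\mathbb R^3}|\partial_3u|^2<\infty$.

**Step 3: the error tends to zero.** As $R\to\infty$, every subsequential $C^1_{\rm loc}$ limit of $u(p^\pm+\cdot)$ is therefore independent of $y_3$. It is a planar solution that vanishes at the origin. By (7.1), it has finite potential energy and is asymptotic to $U$. By (F4), it equals $U$.

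Thus $w(p^\pm+\cdot)\to0$ in $C^1_{\rm loc}$. By (7.2) and dominated convergence, $\int\mathcal E_R\to0$. Now (7.3) gives $\partial_3u\equiv0$. Finally, (7.1) and (F4) identify $u$ as a translate of $U$. ∎

## 8. Proof of Theorem C

Here $E_\varepsilon$ denotes the Landau–de Gennes energy. We use the monotonicity of $r^{-1}E_\varepsilon(B_r)$, the interior bound $|\nabla Q_\varepsilon|\le C/\varepsilon$, and the following results on uniformly bounded local minimizers.

**(L1)** [C, Theorem 1 and Proposition 2]. Under a logarithmic energy bound, the energy measures divided by $|\log\varepsilon|$ subconverge in the interior to $\kappa_*\mathcal H^1|_\Sigma$. Here $\kappa_*>0$ depends only on $a,b,c$, and $\Sigma$ is a stationary, locally finite union of segments. Off $\Sigma$ and a discrete subset of its complement, the maps converge locally uniformly to a map into $f_b^{-1}(0)$. The limit is homotopically nontrivial on small circles around each segment.

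**(L2)** [C, Proposition 8]. There are $\eta,\Lambda_0>0$ such that, for $r\ge\varepsilon/\eta$, the bound $E_\varepsilon(B_{2r})\le\eta r\log(r/\varepsilon)$ implies $E_\varepsilon(B_r)\le\Lambda_0r$.

**(L3)** [FWW1, Theorem 1.1(1)]. Under the hypotheses of Theorem C, $\varepsilon^{-2}f_b(Q_\varepsilon)$ is bounded in $L^1_{\rm loc}(\Omega)$.

**(L4)** [FWW2]; see also [FWW1, Lemma 4.1]. If $E_\varepsilon(B_r)\le\Lambda_0r$ and $s\ge C\varepsilon$, then $|\{|\nabla Q_\varepsilon|>1/s\}\cap B_{r/2}|\le Cs^3$.

Fix $r_0<\frac1{10}\min(1,\operatorname{dist}(K,\partial\Omega))$. We may assume that $\varepsilon$ is small.

**Step 1: a logarithmic bound at every scale.** As in Proposition 3.1, a nonquantized density acts as a barrier. Put
$$q(x,r)=\frac{E_\varepsilon(B_r(x))}{r\log(r/\varepsilon)}.$$
Then $q(x,r_0)\le M_0$ on $K$. Choose $M_1>2M_0$ with $M_1\notin\kappa_*\mathbb Z$. We claim that for some $L$, we have $q(x,r)\le M_1$ whenever $x\in K$ and $L\varepsilon\le r\le r_0$.

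Otherwise there are $\varepsilon_i,x_i,r_i$ with $r_i/\varepsilon_i\to\infty$, $q(x_i,r_i)=M_1$, and $q(x_i,\cdot)\le M_1$ on $[r_i,r_0]$. Monotonicity gives $r_0/r_i\ge r_i/\varepsilon_i\to\infty$.

Rescale about $x_i$ by $r_i$ and apply (L1). By monotonicity and the bound on $q$, the limit has mass exactly $M_1\lambda$ in $B_\lambda$ for every $\lambda>1$. The monotonicity formula for stationary varifolds then makes all segments outside $B_1$ radial. Hence $M_1\in\kappa_*\mathbb Z$, a contradiction.

**Step 2: counting bad balls.** Let $\mathcal B_r=\{x\in K:E_\varepsilon(B_r(x))>\Lambda_0r\}$. After increasing $L$, there is $c_0>0$ such that
$$\int_{B_{4r}(x)}\varepsilon^{-2}f_b(Q_\varepsilon)\ge c_0r\qquad(x\in\mathcal B_r,\ L\varepsilon\le r\le r_0/4).\tag{8.1}$$
If not, Step 1 gives a rescaled sequence on $B_4$ with a logarithmic energy bound and potential energy tending to zero. By (L2), its limit $\Sigma$ contains a segment in $B_3$.

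Following [FWW1, Section 5], take a short thin cylinder around this segment whose side avoids the point singularities. By (L1), each cross-section contains a point where $f_b$ exceeds a fixed positive constant. By the gradient bound, each cross-section then carries a fixed amount of potential energy. This contradiction proves (8.1).

By (8.1) and (L3), any subset of $\mathcal B_r$ can be covered by $C/r$ balls of radius $r/4$ centred in that subset.

**Step 3: summation.** Let $L\varepsilon\le s\le r_0/4$, and consider the radii $r_i=2^{-i}r_0/4\ge s$. Let $K_i$ be the set of $x\in K$ for which $i$ is the first index with $x\notin\mathcal B_{r_i}$.

Each $K_i$ is covered by $C/r_i$ balls of radius $r_i/2$ centred in $K_i$, and (L4) applies to each of them. The remaining points lie in $\mathcal B_r$ for some $r\in[s,2s)$, so they have measure at most $Cs^2$. Therefore
$$|\{x\in K:|\nabla Q_\varepsilon|>1/s\}|\le Cs^2+Cs^3\sum_{r_i\ge s}r_i^{-1}\le Cs^2.$$
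For $s>r_0/4$ this bound is trivial. For $s<L\varepsilon$ the set is empty unless $s\ge\varepsilon/C$, and in that case the bound for $s=L\varepsilon$ suffices. ∎
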